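\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\disc}{\mathsf{disc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Note on Measuring Convex Bodies with Explicit Point Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How well can $N$ points, given by a formula, estimate the volume of every convex body in $[0,1]^d$? The worst error is the \emph{isotropic discrepancy} of the points. Its optimal order is $N^{-2/(d+1)}$ up to logarithms, but the known proofs use randomness, and explicit sets have not done better than the $N^{-1/d}$ of a grid. We settle the planar problem up to a logarithmic factor, by an explicit set with error $O(N^{-2/3}\log^{5/2}N)$. This also improves the best bound known for arbitrary planar sets, Beck's $O(N^{-2/3}\log^4N)$ from 1988. For every $d\geq3$ we give explicit sets that beat the grid by a power of $N$, with an exponent that is $1-\frac1{2d}$ times the optimal one.
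\end{abstract}

\section{Introduction}

\noindent\textbf{Notations.} Constants in $O_d$ and $\Omega_d$ may depend on $d$. The fractional part of $u$ is $\{u\}$, and $e_1,\dots,e_d$ is the standard basis. Point sets may contain repeated points.

\paragraph*{From $\eps$-nets to $\eps$-approximations.}
An \emph{$\eps$-net} for volume in $[0,1]^d$ meets every convex body of volume at least $\eps$. Har-Peled and Jones \cite{hj} constructed explicit nets of this kind, made of points or of flats. An \emph{$\eps$-approximation} has a harder job. The fraction of its points inside any convex body must be within $\eps$ of the volume of the body. The infimum of the $\eps$ for which $P$ is an $\eps$-approximation is the \emph{isotropic discrepancy} $J(P)$ \cite{zar,mat}.

\paragraph*{Isotropic discrepancy.}
In 1975, Schmidt \cite{sch} proved that $J(P)=\Omega_d(N^{-2/(d+1)})$ for every set $P$ of $N$ points. Stute \cite{stu} showed that for $d\geq3$, independent random points match this up to a power of $\log N$. In the plane they do not, as their error is at least of order $N^{-1/2}$. In 1988, Beck \cite{beck} gave a probabilistic construction in the plane with $J(P)=O(N^{-2/3}\log^4N)$. To our knowledge this bound has not been improved since.

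\paragraph*{Explicit constructions.}
We call a set \emph{explicit} if a formula gives its $i$th point in time polylogarithmic in $N$, possibly after some primes have been fixed. Derandomizing a probabilistic proof does not provide this. The explicit bounds we know of all stop at the same place.
\begin{enumerate}[label=(\Roman*),itemsep=0pt]
\item \textsf{Grids and sequences.} The regular grid has $J=O_d(N^{-1/d})$. Larcher \cite{lar} proved bounds of this order for classical low-discrepancy sequences.
\item \textsf{Lattices.} Pillichshammer and Sonnleitner \cite{ps} showed that every integration lattice has $J=\Omega_d(N^{-1/d})$.
\item \textsf{The sphere.} Aistleitner, Brauchart and Dick \cite{abd} bounded spherical cap discrepancy in terms of planar isotropic discrepancy. Digital nets and Fibonacci lattices then give $O(N^{-1/2})$ on the sphere.
\end{enumerate}
The open problem is to find explicit sets that reach Schmidt's exponent, or even just beat $N^{-1/d}$. See \cite{abd,ps} for background.

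\subsection{Our results \& paper organization}

Section~\ref{sec:lb} recalls the lower bound. Section~\ref{sec:plane} gives explicit planar sets with
\[
J(P)=O\bigl(N^{-2/3}\log^{5/2}N\bigr)
\]
(Theorem~\ref{thm:plane}). The exponent $2/3$ is optimal, and the power of the logarithm is smaller than Beck's. Section~\ref{sec:high} gives, for $d\geq3$, explicit sets with
\[
J(P)=O_d\bigl(N^{-\frac{2d-1}{d(d+1)}}\log^dN\bigr)
\]
(Theorem~\ref{thm:high}). This beats $N^{-1/d}$ for all these $d$, but it falls short of Schmidt's exponent.

The planar construction resembles that of \cite{hj}. There, nets of lower dimension are placed on a dyadic hierarchy of parallel walls, each level has its own resolution, and concavity shows that a convex body cannot defeat all the levels. We also put one-dimensional nets on parallel walls and organize the walls dyadically. Here each level is responsible for one range of denominators in the rational approximations to the slope of the boundary. Concavity limits how far this slope can move, and hence how often a body can line up with the points at a given level.

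Several other ingredients are classical. Cutting a sawtooth sum into runs by rational approximation goes back to Voronoi, Vinogradov and van der Corput (see \cite{hux}). Section~\ref{sec:high} uses Korobov's lattices and his root counting \cite{kor}, with a standard Fourier estimate for polytopes (see \cite{cgt}). As we understand it, Beck's random set is also assembled from small pieces of different lattices, and we claim no novelty for that plan. Our contribution is a deterministic choice of the pieces that works for all convex bodies.

\section{Preliminaries}

\subsection{Formal definition of isotropic discrepancy}

\begin{definition}
For a set $P$ of $N$ points in $[0,1]^d$, let $D(K)=|P\cap K|-N\vol(K)$. Let $\disc(P)$ be the supremum of $|D(K)|$ over all convex $K\subseteq[0,1]^d$, and let $J(P)=\disc(P)/N$.
\end{definition}

It suffices to construct sets of geometrically growing sizes.

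\begin{lemma}\label{lem:union}
Let $\gamma,c,C>0$ be constants. Let $P_1,P_2,\dots$ have sizes $N_j\geq2$ with $2\leq N_{j+1}/N_j\leq C$, and suppose that $\disc(P_j)=O(N_j^\gamma\log^cN_j)$. Then for every $N\geq2$ there is an $N$-point set, consisting of copies of the $P_j$ and fewer than $N_1$ other points, with $\disc=O(N^\gamma\log^cN)$.
\end{lemma}
\begin{proof}
Repeatedly take the largest $P_j$ that fits, and finish with arbitrary points. Each $P_j$ is used at most $C$ times. The quantity $\disc$ is subadditive under unions, and the resulting series is geometric.
\end{proof}

\subsection{Concavity and unimodal sections}

The vertical sections of a planar convex set lie between a convex function $g$ and a concave function $f$. Their length $f-g$ is concave on its support, which is the planar case of the Brunn--Minkowski inequality. Extended by zero, it is a unimodal function $\ell$. If $\ell\leq m$, its total variation is at most $2m$. Comparing $\ell(x)$ with $\int_x^{x+1}\ell$ gives
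\begin{equation}\label{eq:riemann}
\Bigl|\sum_{x\in\Z}\ell(x)-\int\ell\Bigr|\leq2m .
\end{equation}

\subsection{The sawtooth function}

Let $\psi(u)=\{u\}-1/2$, so that $\lfloor u\rfloor=u-\psi(u)-1/2$.

\begin{lemma}\label{lem:run}
Let $c/h$ be a reduced fraction. If $|u_j-u_0-jc/h|\leq\eta$ for $0\leq j<h$, then $\bigl|\sum_{j=0}^{h-1}\psi(u_j)\bigr|\leq1/2+2h\eta$.
\end{lemma}
\begin{proof}
For every $\beta$, the numbers $\beta+jc/h$ are equally spaced modulo $1$. Hence $\sum_j\psi(\beta+jc/h)=\psi(h\beta)\in[-\frac12,\frac12]$. The function $\psi(u)-u$ is non-increasing, so $|u'-u|\leq\eta$ implies
\[
\psi(u+\eta)-2\eta\leq\psi(u')\leq\psi(u-\eta)+2\eta .
\]
Apply this with $u=u_0+jc/h$ and $u'=u_j$, and sum over $j$.
\end{proof}

\section{Lower bound}\label{sec:lb}

We include Schmidt's argument, as it explains the exponent that we aim for.

\begin{lemma}[Schmidt \cite{sch}]\label{lem:lb}
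Every set $P$ of $N$ points in $[0,1]^d$ has $J(P)=\Omega_d(N^{-2/(d+1)})$.
\end{lemma}
\begin{proof}
Assume that $N$ is large. A cap of volume $1/(2N)$ of the inscribed ball has diameter $O_d(N^{-1/(d+1)})$. So there are $M=\Omega_d(N^{(d-1)/(d+1)})$ disjoint such caps. An empty cap has $D=-1/2$, and any other cap has $D\geq1/2$. Remove the empty caps from the ball to get $K_1$, and remove the non-empty ones instead to get $K_2$. Both sets are convex, and $D(K_1)-D(K_2)\geq M/2$.
\end{proof}

\section{Constructing approximations in the plane}\label{sec:plane}

\subsection{Preliminaries}

Let $m=2^k$ with $k\geq1$. For $0\leq i<m$ with binary expansion $i=\sum_jb_j2^j$, let $\alpha_i=\sum_jb_j2^{-j-1}$. This is van der Corput's bit reversal.

For a power of two $s\leq m$, a \emph{group of size $s$} is a set $G$ of $s$ consecutive indices that starts at a multiple of $s$. Inside $G$ only the lowest $\log_2s$ bits vary. So there is a number $\beta_G$ such that
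\begin{equation}\label{eq:group}
\{\alpha_i : i\in G\}=\{\beta_G+a/s : a=0,\dots,s-1\}.
\end{equation}

\subsection{Construction}

The set consists of the $m^3$ points
\[
P_m=\Bigl\{\Bigl(\frac{x}{m^2},\ \frac{j+\{\alpha_{\lfloor x/m\rfloor}\,x\}}{m}\Bigr)\ :\ x,j\in\Z,\ 0\leq x<m^2,\ 0\leq j<m\Bigr\}.
\]
For the analysis, stretch the unit square to $[0,m^2]\times[0,m]$, so that the points have density one. The vertical line at the integer $x$ is \emph{column $x$}. The columns with $\lfloor x/m\rfloor=i$ form \emph{strip $i$}. Such a column carries the elements of $\Z+\alpha_ix$ that lie in $[0,m)$.

\paragraph*{Intuition.}
Inside strip $i$ the points form a lattice. A boundary of slope $\sigma$ causes a large error there only if $\sigma-\alpha_i$ is close to a fraction with a small denominator. By \eqref{eq:group}, the strips of one group shift $\sigma$ by all the multiples of $1/s$, and few of these shifts can produce such a fraction. A body could try to adjust its slope from strip to strip, but the slope of a convex boundary is monotone and so has little room to move. Small denominators are controlled by large groups, and large denominators by small groups.

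\subsection{Analysis}

Let $f$ be a convex or concave function. Its \emph{slopes} $\sigma(x)=f(x+1)-f(x)$ are monotone in $x$. For an interval $I$ of columns, put
\[
S(I)=\sum_{x\in I}\psi\bigl(f(x)-\alpha_{\lfloor x/m\rfloor}\,x\bigr).
\]
In the next two lemmas, $I$ meets $n\geq1$ strips, and $|\sigma(x)|\leq\tau$ for all $x\in I$, where $1/m\leq\tau\leq1$. Let $\mu=\sqrt{n\tau}$, and let $T$ be the largest power of two that is at most $\sqrt{n/\tau}$. Since $n\leq m$, we have
\begin{equation}\label{eq:T}
1\leq T\leq m,\qquad T\tau\leq\mu,\qquad n/T\leq2\mu,\qquad T^2\tau\leq m .
\end{equation}

Let $\rho\leq T$ be a power of two. A pair consisting of a strip $i$ and a reduced fraction $c/h$ is \emph{$\rho$-resonant} if $h\leq\rho$ and some column $x\in I$ of strip $i$ satisfies
\begin{equation}\label{eq:res}
|\sigma(x)-\alpha_i-c/h|\leq\frac1{h\rho}.
\end{equation}
Let $W_\rho$ be the sum of $1/h$ over all $\rho$-resonant pairs.

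\begin{lemma}\label{lem:res}
We have $W_\rho=O\bigl(\mu k^2+k+(\mu k+1)\,T/\rho\bigr)$.
\end{lemma}
\begin{proof}
Write $h=2^vh_0$ with $h_0$ odd, and let $q$ be the power of two with $q\leq h_0<2q$. Fix $v$ and $q$, and let $M$ be the number of $\rho$-resonant pairs with these parameters. We may assume that $2^vq\leq\rho$. The right side of \eqref{eq:res} is at most $\delta=1/(2^vq\rho)$.

We use the groups of size $s=T/q$. This is a power of two with $2^v\leq s\leq m$. At most $n/s+2$ of these groups meet $I$. For such a group $G$, the slopes at the columns of $I$ in its strips lie in an interval of some length $V_G$. By monotonicity we may take $\sum_GV_G\leq2\tau$.

Consider a resonant pair $(i,c/h)$ with $i\in G$. Write $\alpha_i=\beta_G+a/s$ as in \eqref{eq:group}, and set
\[
r=s\Bigl(\frac ch+\frac as\Bigr)=\frac{s}{2^v}\cdot\frac{c}{h_0}+a .
\]
Since $h_0$ is odd and coprime to $c$, the reduced denominator of $r$ is $h_0$. By \eqref{eq:res}, $r$ lies in an interval of length $s(V_G+2\delta)$ that depends only on $G$. Distinct fractions with denominators below $2q$ are more than $1/(4q^2)$ apart. So $r$ takes at most $1+4q^2s(V_G+2\delta)$ values.

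Now fix $r$, which also fixes $h_0$. The integer $rh_0-ah_0=(s/2^v)c$ is divisible by $s/2^v$. As $h_0$ is odd, this determines $a$ modulo $s/2^v$, leaving at most $2^v$ values of $a$. Each of them determines $i$ and $c/h$. Therefore
\[
M\leq2^v\Bigl[\Bigl(\frac ns+2\Bigr)\bigl(1+8q^2s\delta\bigr)+8q^2s\tau\Bigr].
\]
Here $q^2s\delta=T/(2^v\rho)$. By \eqref{eq:T}, $n/s\leq2q\mu$ and $q^2s\tau\leq q\mu$. So these pairs contribute to $W_\rho$ at most
\[
\frac{M}{2^vq}=O\Bigl(\Bigl(\mu+\frac1q\Bigr)\Bigl(1+\frac{T}{2^v\rho}\Bigr)\Bigr).
\]
Each of $v$ and $q$ takes at most $k+1$ values, and the sums of $1/q$ and of $2^{-v}$ are bounded. Summing gives the claim.
\end{proof}

\begin{lemma}\label{lem:range}
We have $|S(I)|=O\bigl(m(\mu k^2+k)\bigr)$.
\end{lemma}
\begin{proof}
We cut the part of $I$ in each strip $i$ into \emph{runs}, from left to right. Let $x$ be its first unused column. Let $\rho$ be the largest power of two that exceeds neither $T$ nor the number of its unused columns. Dirichlet's approximation theorem gives a reduced fraction $c/h$ with $h\leq\rho$ that satisfies \eqref{eq:res} at $x$. The next run consists of the $h$ columns starting at $x$, and its \emph{scale} is $\rho$.

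Let $V$ be the difference between the largest and smallest slope on this run. For $0\leq j<h$, the numbers $u_j=f(x+j)-\alpha_i(x+j)$ satisfy
\[
|u_j-u_0-jc/h|\leq h\Bigl(\frac1{h\rho}+V\Bigr)\leq\frac1h+hV .
\]
By Lemma~\ref{lem:run}, the run contributes at most $5/2+2T^2V$ to $|S(I)|$. By monotonicity the values $V$ of all runs add up to at most $2\tau$. So the terms $2T^2V$ add up to at most $4m$, and it remains to count the runs.

A run of scale $\rho$ comes with a $\rho$-resonant pair $(i,c/h)$. If $\rho=T$, a given pair accounts for at most $m/h$ runs, since the strip has $m$ columns. If $\rho<T$, the run lies among the last $2\rho$ columns of $I$ in the strip, so the pair accounts for at most $2\rho/h$ runs. By Lemma~\ref{lem:res}, the number of runs is at most
\[
mW_T+\sum_{\rho<T}2\rho W_\rho
=O\Bigl((m+T)(\mu k^2+k)+kT(\mu k+1)\Bigr)
=O\bigl(m(\mu k^2+k)\bigr).\qedhere
\]
\end{proof}

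\begin{lemma}\label{lem:saw}
Let $f$ be convex or concave on an interval $I$ of columns, with values in an interval of length $m$. Then $|S(I)|=O(mk^{5/2})$.
\end{lemma}
\begin{proof}
Discard the last column, so that all slopes are defined. As $f$ has at most two monotone pieces, $\sum_x|\sigma(x)|\leq2m$. The columns with $|\sigma|>1$ thus contribute $O(m)$.

Split the other columns into at most $2k+1$ intervals. One is given by $|\sigma|\leq1/m$. For it we take $\tau=1/m$, so that $\mu\leq1$. The others are given by $\tau/2<\sigma\leq\tau$ and by $\tau/2<-\sigma\leq\tau$, for $\tau=2/m,4/m,\dots,1$. If such an interval has $X$ columns, it meets at most $X/m+2$ strips, so $\mu^2\leq X\tau/m+2\tau$. Over these intervals,
\[
\sum X\tau\leq2\sum_x|\sigma(x)|\leq4m\qquad\text{and}\qquad\sum\tau\leq4 .
\]
Hence $\sum\mu^2\leq13$ over all the intervals, and $\sum\mu=O(\sqrt k)$ by Cauchy--Schwarz. Summing Lemma~\ref{lem:range} gives $O(mk^{5/2}+mk^2)$.
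\end{proof}

\begin{lemma}\label{lem:plane}
We have $\disc(P_m)=O(mk^{5/2})$.
\end{lemma}
\begin{proof}
Let $K\subseteq[0,m^2]\times[0,m]$ be convex. Let $I$ be the set of integers in the interior of its projection to the first axis. At most two other columns meet $K$, and each has $m$ points.

For $x\in I$, let $g(x)\leq f(x)$ be the ends of the section of $K$. Put $\gamma_x=\alpha_{\lfloor x/m\rfloor}x$ and $\eta=m^{-2}$. The number of points of $K$ on column $x$ is between
\[
\lfloor f(x)-\eta-\gamma_x\rfloor-\lfloor g(x)-\gamma_x\rfloor
\quad\text{and}\quad
\lfloor f(x)-\gamma_x\rfloor-\lfloor g(x)-\eta-\gamma_x\rfloor .
\]
Sum either bound over $I$, and write the floors in terms of $\psi$. The result is $\sum_{x\in I}(f(x)-g(x))+O(1)$, plus or minus two sums covered by Lemma~\ref{lem:saw}. By \eqref{eq:riemann}, the first sum is within $O(m)$ of the area of $K$.
\end{proof}

Lemmas~\ref{lem:plane} and~\ref{lem:union}, with the sizes $8^k$, now give the main result.

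\begin{theorem}\label{thm:plane}
For every $N\geq2$, there is an explicit set $P$ of $N$ points in $[0,1)^2$ with $J(P)=O(N^{-2/3}\log^{5/2}N)$. When $N=m^3$ and $m$ is a power of two, one can take $P=P_m$.
\end{theorem}

\begin{remark}
(A) Computing a point of $P_m$ takes one bit reversal and a constant number of arithmetic operations.

(B) It is proved in \cite{abd} that the image of a set $P\subset[0,1)^2$ under Lambert's cylindrical equal-area map has normalized spherical cap discrepancy $O(J(P))$. Theorem~\ref{thm:plane} therefore gives explicit sets on $\mathbb S^2$ with cap discrepancy $O(N^{-2/3}\log^{5/2}N)$. The optimal exponent for caps is $3/4$ \cite{mat}, and we do not reach it.
\end{remark}

\section{Constructing approximations in higher dimensions}\label{sec:high}

\subsection{Construction}

Let $d\geq3$, and let $s\geq2$ be an integer. Put $R=s^{d-1}$ and $m=sR=s^d$, and fix a prime $p$ with $m\leq p\leq2m$. For a residue $t$ modulo $p$, the Korobov lattice is
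\[
L_t=\bigl\{\bigl(\{j/p\},\{jt/p\},\dots,\{jt^{d-1}/p\}\bigr) : 0\leq j<p\bigr\}.
\]
We work in $[0,m]^d$ and scale down by $m$ at the end. The \emph{cell} $z+[0,1)^d$, for $z\in\{0,\dots,m-1\}^d$, receives the points $z+L_{t(z)}$, where
\[
t(z)=\sum_{j=1}^d(z_j\bmod s)\,s^{j-1}.
\]
The resulting set $P$ has $N=pm^d$ points. Group the cells into $R^d$ \emph{blocks}, which are cubes of side $s$. The cells of one block receive distinct residues $t$.

\paragraph*{Intuition.}
This is a one-level version of the planar hierarchy. By convexity, the boundary of a body has an almost constant normal in a typical block. One lattice can be very bad for this normal, but many distinct Korobov lattices cannot all be bad for it.

\subsection{Analysis}

Let $U$ be a set of at most $4d$ unit vectors that includes $\pm e_1,\dots,\pm e_d$. A \emph{$U$-polytope} is an intersection of $[0,1]^d$ with closed halfspaces whose outer normals are in $U$. Let $E_U(t)$ be the supremum of $\bigl||L_t\cap\Pi|/p-\vol(\Pi)\bigr|$, where $\Pi$ ranges over the $U$-polytopes and their interiors.

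\begin{lemma}\label{lem:kor}
For every set $Z$ of residues modulo $p$, we have $\sum_{t\in Z}E_U(t)=O_d(|Z|/R+\log^dR)$.
\end{lemma}
\begin{proof}
Let $\Pi$ be a $U$-polytope. Move each of its defining halfspaces, including those of the cube, outward or inward by $1/R$. This gives polytopes $\Pi^+$ and $\Pi^-$ in $[-1,2]^d$ whose volumes are within $O_d(1/R)$ of $\vol(\Pi)$.

Fix a smooth probability density supported in the open unit ball, and let $\kappa$ be its rescaling to radius $1/R$. Put $G^\pm=1_{\Pi^\pm}*\kappa$. Then $G^-\leq1_{\operatorname{int}\Pi}\leq1_\Pi\leq G^+$. On $[0,1)^d$ these inequalities also hold for the $\Z^d$-periodizations of $G^\pm$. By Poisson summation, the average of the periodization over $L_t$ is the sum of $\widehat{G^\pm}(\xi)$ over all $\xi\in\Z^d$ with
\begin{equation}\label{eq:dual}
\xi_1+\xi_2t+\dots+\xi_dt^{d-1}\equiv0\pmod p .
\end{equation}
The term $\xi=0$ is $\vol(\Pi^\pm)$. We bound the other terms in a way that depends only on $U$.

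Let $F$ be a face of $\Pi^\pm$ of positive dimension, parallel to the subspace $V$, and let $\xi_V$ be the projection of $\xi$ to $V$. If $|\xi_V|\geq1$, the divergence theorem within $F$ gives
\[
\Bigl|\int_Fe^{-2\pi i\ip\xi x}\Bigr|\leq\frac1{2\pi|\xi_V|}\sum_{F'}\Bigl|\int_{F'}e^{-2\pi i\ip\xi x}\Bigr|,
\]
where $F'$ ranges over the facets of $F$. If $|\xi_V|<1$, we bound the integral by $O_d(1)$, and note that the projections of $\xi$ to subspaces of $V$ are also shorter than $1$. By induction on the dimension,
\[
|\widehat{1_{\Pi^\pm}}(\xi)|\leq O_d(1)\sum_{V_1\subset\dots\subset V_d}\ \prod_{j=1}^d\frac1{1+|\xi_{V_j}|}.
\]
The sum is over the $O_d(1)$ chains in which $\dim V_j=j$ and each $V_j$ is the orthogonal complement of a subset of $U$.

For each chain, choose an orthonormal basis with $v_j\in V_j$, so that $|\xi_{V_j}|\geq|\ip\xi{v_j}|$. Since $|\widehat\kappa(\xi)|=O_d((1+|\xi|/R)^{-d})$, we get $|\widehat{G^\pm}(\xi)|=O_d(w(\xi))$, where
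\[
w(\xi)=(1+|\xi|/R)^{-d}\sum_{\text{chains}}\ \prod_{j=1}^d\frac1{1+|\ip\xi{v_j}|}.
\]
The function $w$ changes by a factor $O_d(1)$ on any unit cube, so its sum over $\Z^d$ is comparable to its integral. Integrating each term in its own basis gives
\[
\sum_{\xi\in\Z^d}w(\xi)=O_d\Bigl(\Bigl(\int_{\R}\frac{dy}{(1+|y|)(1+|y|/R)}\Bigr)^d\Bigr)=O_d(\log^dR).
\]
Also $w(\xi)=O_d(R^d|\xi|^{-d-1})$ for $\xi\neq0$. As $R\leq p$, the nonzero $\xi\in p\Z^d$ have total weight $O_d(1/p)=O_d(1/R)$.

Thus $E_U(t)$ is $O_d(1/R)$, plus $O_d(1)$ times the weight of the solutions $\xi\notin p\Z^d$ of \eqref{eq:dual}. Each such $\xi$ solves \eqref{eq:dual} for at most $d-1$ residues $t$. Summing over $Z$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\phi$ be a convex function on $\R^{d-1}$ that is $1$-Lipschitz in each coordinate. Tile $[0,m]^{d-1}$ by $R^{d-1}$ closed cubes of side $s$. For each cube $B'$ there are a vector $g_{B'}$ and a number $\omega_{B'}$ such that $\phi-\ip{g_{B'}}{\cdot}$ is $\omega_{B'}$-Lipschitz on $B'$, and $\sum_{B'}\omega_{B'}=O_d(R^{d-2})$.
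\end{lemma}
\begin{proof}
Put $A=2(d-1)s$. Let $y$ be the center of $B'$, let $g_{B'}$ be a subgradient of $\phi$ at $y$, and let
\[
\Delta(y)=\sum_{j=1}^{d-1}\bigl(\phi(y+Ae_j)+\phi(y-Ae_j)-2\phi(y)\bigr).
\]
The function $\tilde\phi(x)=\phi(x)-\phi(y)-\ip{g_{B'}}{x-y}$ is convex and nonnegative, and its values at the points $y\pm Ae_j$ add up to $\Delta(y)$. So $0\leq\tilde\phi\leq\Delta(y)$ on the convex hull of these points. This hull contains the cube of side $4s$ centered at $y$, and hence the ball of radius $s$ around every point of $B'$. It follows that $\tilde\phi$ is Lipschitz on $B'$ with constant $\omega_{B'}=\Delta(y)/s$.

Sum the $j$th term of $\Delta$ along a row of centers parallel to $e_j$. The row splits into at most $2(d-1)$ progressions with step $A$. On each progression the sum telescopes to at most $2A$. There are $R^{d-2}$ rows for each $j$, so $\sum_y\Delta(y)=O_d(sR^{d-2})$.
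\end{proof}

\begin{lemma}\label{lem:high}
We have $\disc(P)=O_d(pR^{d-1}\log^dR)$.
\end{lemma}
\begin{proof}
Let $K\subseteq[0,m]^d$ be convex and non-empty, with support function $h_K$. For $e\in\{\pm e_1,\dots,\pm e_d\}$, define
\[
F_e(x)=\max\bigl\{\ip ux-h_K(u) : \|u\|_\infty=\ip ue=1\bigr\}=\ip ex+\phi_e(x'),
\]
where $x'$ is the projection of $x$ along $e$. The function $\phi_e$ satisfies the assumptions of Lemma~\ref{lem:flat}. The set $K$ contains every point at which all the $F_e$ are negative, and no point at which some $F_e$ is positive.

Call a cell \emph{cut} if some $F_e$ vanishes on a point of its closure. Any other cell lies inside $K$ or misses it. Since each cell has exactly $p$ points, only cut cells cause an error. The zero set of $F_e$ is a Lipschitz graph. It meets $O_d(1)$ cells in each row of cells parallel to $e$, and $O_d(1)$ blocks in each such row of blocks. So $O_d(R^{d-1})$ blocks contain cut cells, and each of them contains $O_d(s^{d-1})=O_d(R)$ cut cells.

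Fix a block $B$. For each $e$, apply Lemma~\ref{lem:flat} to $\phi_e$, and let $g_e$ and $\omega_e$ belong to the projection of $B$ along $e$. Put $u_e=e+g_e$, so $|u_e|\geq1$. Let $U_B$ consist of the vectors $u_e/|u_e|$ and $\pm e_1,\dots,\pm e_d$.

Consider a cut cell $Q$ of $B$ that meets $K$. If $F_e$ has no zero in the closure of $Q$, it is negative there and can be ignored. If $F_e(x_0)=0$ for some $x_0$ in the closure, then
\[
|F_e(x)-\ip{u_e}{x-x_0}|\leq\sqrt d\,\omega_e\qquad\text{for all }x\in Q .
\]
Hence, after translating $Q$ to the origin, $K\cap Q$ contains the interior of one $U_B$-polytope and is contained in another. Their volumes differ by $O_d(\sum_e\omega_e)$, where the sum is over those $e$ for which $F_e$ has a zero in the closure of $Q$. The error in $Q=z+[0,1)^d$ is therefore at most
\[
p\,E_{U_B}(t(z))+O_d\Bigl(p\sum_e\omega_e\Bigr).
\]

The cells of $B$ have distinct residues. By Lemma~\ref{lem:kor}, the first terms add up to $O_d(p\log^dR)$ in each block, and to $O_d(pR^{d-1}\log^dR)$ overall. For the second terms, fix $e$. The zero set of $F_e$ meets $O_d(R)$ cells above each cube of Lemma~\ref{lem:flat}. So these terms add up to $O_d(pR\cdot R^{d-2})$.
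\end{proof}

Dividing by $N=ps^dR^d$ gives $J(P)=O_d(s^{-(2d-1)}\log^ds)$, while $s^{d(d+1)}\leq N\leq2s^{d(d+1)}$. Applying Lemma~\ref{lem:union} with $s=2,4,8,\dots$ gives our second result.

\begin{theorem}\label{thm:high}
For every $d\geq3$ and $N\geq2$, there is an explicit set $P$ of $N$ points in $[0,1)^d$ with
\[
J(P)=O_d\Bigl(N^{-\frac{2}{d+1}\left(1-\frac1{2d}\right)}\log^dN\Bigr).
\]
The construction uses $O(\log N)$ primes, each of size $O(N^{1/(d+1)})$.
\end{theorem}

\begin{remark}
For $d=3$ the exponent is $5/12$, compared with $1/3$ for the grid and $1/2$ in Lemma~\ref{lem:lb}. For large $d$, it is almost twice the exponent of the grid.
\end{remark}

\section{Conclusions}

In the plane, explicit sets now attain the optimal exponent. A factor of $\log^{5/2}N$ separates Theorem~\ref{thm:plane} from Lemma~\ref{lem:lb}, and we do not know whether any logarithm is necessary.

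For $d\geq3$, the main question left open is whether explicit sets can reach the exponent $2/(d+1)$. The planar proof uses every level of the hierarchy, and it relies on the fact that fractions with bounded denominators are well separated. In higher dimensions, rational points can crowd along rational subspaces, and a proof using all the levels would have to control this.

\begin{thebibliography}{99}\small
\bibitem{abd} C.~Aistleitner, J.~S.~Brauchart and J.~Dick. Point sets on the sphere $\mathbb S^2$ with small spherical cap discrepancy. \emph{Discrete Comput. Geom.} 48 (2012), 990--1024.
\bibitem{beck} J.~Beck. On the discrepancy of convex plane sets. \emph{Monatsh. Math.} 105 (1988), 91--106.
\bibitem{cgt} L.~Colzani, G.~Gigante and G.~Travaglini. Trigonometric approximation and a general form of the Erd\H{o}s--Tur\'an inequality. \emph{Trans. Amer. Math. Soc.} 363 (2011), 1101--1123.
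\bibitem{hj} S.~Har-Peled and M.~Jones. A note on stabbing convex bodies with points, lines, and flats. arXiv:2007.09874.
\bibitem{hux} M.~N.~Huxley. \emph{Area, Lattice Points, and Exponential Sums}. Oxford University Press, 1996.
\bibitem{kor} N.~M.~Korobov. Properties and calculation of optimal coefficients. \emph{Dokl. Akad. Nauk SSSR} 132 (1960), 1009--1012.
\bibitem{lar} G.~Larcher. \"Uber die isotrope Diskrepanz von Folgen. \emph{Arch. Math.} 46 (1986), 240--249.
\bibitem{mat} J.~Matou\v{s}ek. \emph{Geometric Discrepancy}. Springer, 1999.
\bibitem{ps} F.~Pillichshammer and M.~Sonnleitner. A note on isotropic discrepancy and spectral test of lattice point sets. \emph{J. Complexity} 58 (2020), 101441.
\bibitem{sch} W.~M.~Schmidt. Irregularities of distribution IX. \emph{Acta Arith.} 27 (1975), 385--396.
\bibitem{stu} W.~Stute. Convergence rates for the isotrope discrepancy. \emph{Ann. Probab.} 5 (1977), 707--723.
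\bibitem{zar} S.~K.~Zaremba. La discr\'epance isotrope et l'int\'egration num\'erique. \emph{Ann. Mat. Pura Appl.} 87 (1970), 125--136.
\end{thebibliography}

\end{document}
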